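\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Di}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cp}{\operatorname{Cap}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Cyclic Vectors for the Dirichlet Space and other Besov-Sobolev Spaces, and the Failure of the Brown-Shields Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We disprove the conjecture of Brown and Shields that an outer function in the Dirichlet space is cyclic whenever its boundary zero set has logarithmic capacity zero. The counterexample is smooth on the closed disk, and its zero set can be made null for any prescribed Hausdorff gauge. It is noncyclic in every Besov-Sobolev space $B_2^\sigma$ with $0\le\sigma<1/2$, and it yields a counterexample in the Drury-Arveson space.

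In place of the conjecture we prove that a nonzero $f\in B_2^\sigma$ is cyclic if and only if
\[
\lim_{\ep\to0}\cp^{1/\ep^2}\{z\in\D:|f(z)|<\ep\}=0,
\]
where $\cp^M$ is the capacity formed with complex measures of mass one and variation at most $M$. In terms of ordinary capacity, an outer function in the Dirichlet space is cyclic provided
\[
\liminf_{\ep\to0}\ \cp\{z\in\D:|f(z)|<\ep\}\,\log\log\frac1\ep<\infty ,
\]
and this rate cannot be relaxed by any factor tending to infinity.
\end{abstract}

\tableofcontents

\section{Overview}

We study cyclic vectors in the spaces of holomorphic functions that lie between the Dirichlet space and the Hardy space. Section 2 recalls the problem, describes the results and draws some consequences, including one on the ball. Section 3 contains the tools, which are an inequality on a tree of arcs and several estimates with positive kernels. The three main theorems are proved in Section 4. A short appendix constructs the smooth outer function used in the counterexample.

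\section{Introduction}

\subsection{Function Spaces}

Let $\D$ be the unit disk and $\T$ its boundary. For $0\le\sigma<1/2$ put $L^2_\sigma=L^2(\D,(1-|z|^2)^{2\sigma}dA)$, and let $B_2^\sigma$ consist of the holomorphic $g$ with $g'\in L^2_\sigma$. The Dirichlet space is $\Di=B_2^0$, and the excluded endpoint $\sigma=1/2$ corresponds to the Hardy space $H^2$. We use the norm whose reproducing kernel is
\[
k(z,w)=1+\log\frac1{1-z\overline w}\quad(\sigma=0),\qquad
k(z,w)=\frac1{(1-z\overline w)^{2\sigma}}\quad(\sigma>0).
\]
Thus $\|g\|^2\approx|g(0)|^2+\|g'\|_{L^2_\sigma}^2\approx\sum_j(1+j)^{1-2\sigma}|\widehat g(j)|^2$. In this range of $\sigma$ the real part of the kernel is positive, and
\begin{equation}
\re k(z,w)\approx
\begin{cases}
\log(4/|1-z\overline w|), & \sigma=0,\\
|1-z\overline w|^{-2\sigma}, & \sigma>0.
\end{cases}
\label{pos}
\end{equation}

The energy of a complex measure $\nu$ with compact support in $\D$ is
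\[
\En(\nu)=\iint k(z,w)\,d\nu(z)\,d\overline\nu(w).
\]
It is the squared norm of the functional $g\mapsto\int g\,d\nu$. For positive $\nu$ it equals $\iint\re k\,d\nu\,d\nu$, and this expression defines the energy of positive measures on $\overline\D$.

\begin{definition}
For $S\subset\overline\D$, $\cp(S)$ is the supremum of $1/\En(\mu)$ over probability measures $\mu$ with compact support in $S$. For $S\subset\D$ and $M\ge1$, $\cp^M(S)$ is the supremum of $1/\En(\nu)$ over complex measures with compact support in $S$ that satisfy
\[
\nu(S)=1,\qquad|\nu|(S)\le M .
\]
Both quantities are zero if $S$ is empty.
\end{definition}

Note that $\cp^1=\cp$. For $\sigma=0$ and $S\subset\T$, $\cp$ is logarithmic capacity. By (\ref{pos}), a set of logarithmic capacity zero has capacity zero for every $\sigma$.

\subsection{Cyclic Vectors}

Let $[f]$ be the closure in $B_2^\sigma$ of the polynomial multiples of $f$. The function $f$ is \emph{cyclic} if $[f]=B_2^\sigma$, or equivalently if $1\in[f]$. By Beurling's theorem the cyclic vectors of $H^2$ are the outer functions. In $\Di$ there is a second obstruction. A cyclic function must be outer, and the set where its radial limit vanishes must have logarithmic capacity zero. In 1984 Brown and Shields \cite{BS} asked whether these two conditions are sufficient. The affirmative answer is known as the Brown-Shields conjecture; see \cite[Chapter 9]{EKMR}.

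The earlier results known to us all support the conjecture. Brown and Cohn \cite{BC} showed that every compact set of capacity zero is the zero set of \emph{some} cyclic function. Now let $f\in\Di$ be outer and continuous on $\overline\D$, let $E$ be its zero set, and let $E_t$ be the $t$-neighborhood of $E$ in $\T$. Hedenmalm and Shields \cite{HS} proved that $f$ is cyclic if $E$ is countable; see also Richter and Sundberg \cite{RS}. El-Fallah, Kellay and Ransford obtained the same conclusion if $\cp(E_t)$ tends to zero fast enough \cite{EKR1}, and also \cite{EKR2} if
\begin{equation}
|E_t|=O(t^\alpha)\ \text{ for some }\alpha>0,\qquad\text{and}\qquad\int_0^1\frac{dt}{|E_t|}=\infty .
\label{ekr}
\end{equation}
They treated generalized Cantor sets for $\sigma>0$ in \cite{EKR3}. Aleman and Richter \cite{AR} gave sufficient conditions in terms of iterated logarithms of $f$.

We show (Theorem \ref{counter}) that the conjecture is false. There is an outer function, smooth on $\overline\D$, whose zero set has logarithmic capacity zero and which is not cyclic in any $B_2^\sigma$, $0\le\sigma<1/2$. No smallness condition expressed by a Hausdorff measure repairs the statement.

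The zero set has to be replaced by the sublevel sets
\[
\Omega_\ep=\{z\in\D:|f(z)|<\ep\}.
\]
We prove (Theorem \ref{criterion}) that a nonzero $f\in B_2^\sigma$ is cyclic if and only if
\begin{equation}
\lim_{\ep\to0}\cp^{1/\ep^2}(\Omega_\ep)=0 .
\label{crit}
\end{equation}
This condition involves complex measures, and it is natural to ask how much can be said with positive measures alone. For $\sigma=0$ we show (Theorem \ref{sharp}) that an outer function is cyclic if
\begin{equation}
\liminf_{\ep\to0}\ \cp(\Omega_\ep)\,\log\log\frac1\ep<\infty ,
\label{loglog}
\end{equation}
and that the rate is best possible.

One of our tools comes from the work of Arcozzi, Rochberg and Sawyer \cite{ARS} on Carleson measures. They model $B_2^\sigma$ on the Bergman tree. They also use a $TT^*$ argument and (\ref{pos}) to turn an inequality for holomorphic functions into one for a positive kernel. The tree model resembles the tree of arcs in the counterexample, whose proof is elementary. The positive kernel argument supplies the estimate for the Cauchy transform on which the proofs of (\ref{crit}) and (\ref{loglog}) rest.

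The example works because smallness of a function can move toward the root of the tree in two ways. Where the tree branches heavily, finite energy carries smallness from the many children to their common parent. Along a path without branching, subharmonicity of $\log|g|$ carries a fraction of the logarithm of the smallness. Long paths without branching make the capacity zero. We follow each such path by so much branching that the surviving fraction is enough to start the next step.

The pairing of a Poincar\'e inequality with Jensen's inequality is familiar from the uniqueness theorems of Carleson \cite{Car} and of Maz'ya and Havin; see \cite{KLZ}. The new point is to iterate it through infinitely many generations, on a set which is not a set of uniqueness.

We do not have a geometric description of $\cp^M$ comparable to the tree condition of \cite{ARS}, and we determine the sharp rate only for $\sigma=0$.

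\subsection{Applications and special cases}

We give the consequences first. They quote results from Sections 3 and 4, and nothing proved here is used later.

\subsubsection{Invariant subspaces}

For a Borel set $Z\subset\T$ let $\Di_Z$ consist of the functions in $\Di$ whose radial limits vanish on $Z$ outside a set of capacity zero. The standard shift invariant subspaces of $\Di$ are the spaces $\theta H^2\cap\Di_Z$ with $\theta$ inner.

\begin{corollary}
There is a nonzero closed shift invariant subspace of $\Di$ which is not of the form $\theta H^2\cap\Di_Z$.
\end{corollary}

\begin{proof}
Take $[f]$ with $f$ as in Theorem \ref{counter}. If it had this form, then $\theta$ would be constant because $f$ is outer, and $Z$ would have capacity zero because the zero set of $f$ does. This would give $[f]=\Di$.
\end{proof}

\subsubsection{The Drury-Arveson Hardy space and other spaces on the ball}

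For $\sigma\ge0$ the space $B_2^\sigma(\mathbb B_d)$ on the unit ball of $\mathbb C^d$ has an equivalent norm in which the monomials are orthogonal and
\[
\|z^\alpha\|^2=\frac{\alpha!}{|\alpha|!}(1+|\alpha|)^{1-2\sigma}.
\]
The case $\sigma=1/2$ is the Drury-Arveson space $H^2_d$. We say that a measure on the sphere has finite energy if integration of polynomials against it is bounded in this norm. For the potential theory of $H^2_d$ see \cite{CH}.

\begin{theorem}
Let $0\le\sigma<(d+1)/4$; this includes $H^2_d$ for every $d\ge2$. There is a noncyclic $G\in B_2^\sigma(\mathbb B_d)$, smooth on the closed ball, whose restriction to every slice is outer and whose zero set carries no probability measure of finite energy.
\end{theorem}

\begin{proof}
We use a standard embedding of spaces on the disk, as in \cite{APRSS}. Put $m=\min\{d,1+\lfloor4\sigma\rfloor\}$ and $\tau=\sigma-(m-1)/4$, so that $0\le\tau<1/2$. The polynomial $q(z)=m^{m/2}z_1\cdots z_m$ maps $\mathbb B_d$ into $\D$. Stirling's formula gives $\|q^j\|^2\approx(1+j)^{1-2\tau}$. Hence $g\mapsto g\circ q$ is an isomorphism of $B_2^\tau$ onto the closed span of the powers of $q$. Let $\Pi$ be the orthogonal projection onto that span.

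Set $G=f\circ q$ with $f$ from Theorem \ref{counter}. For a polynomial $P$ we have $\Pi(PG)=(\Pi P)G$, so cyclicity of $G$ would imply cyclicity of $f$ in $B_2^\tau$. The slice functions are $\lambda\mapsto f(c\lambda^m)$ with $|c|\le1$, and these are outer.

Finally, a probability measure of finite energy on the zero set of $G$ would be pushed forward by $q$ to a probability measure $\mu$ on the zero set of $f$ with $\sum_{j\ge1}j^{2\tau-1}|\widehat\mu(j)|^2<\infty$. Such a measure has finite logarithmic energy, which is impossible.
\end{proof}

\subsubsection{Other exponents and earlier conditions}

For $1<p<\infty$ and $0\le\sigma<1/p$, the space $B_p^\sigma$ is defined by $\int|g'|^p(1-|z|^2)^{p+\sigma p-2}dA<\infty$. Since integral means increase with the radius, its norm dominates the norm (\ref{lip}) below with $\gamma=1/p-\sigma$. The proof of Theorem \ref{counter} therefore shows that the same $f$ is noncyclic in all of these spaces.

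The first hypothesis in (\ref{ekr}) cannot be dropped. Indeed, in the notation of Subsection \ref{tree}, $|E_t|\le CN_nt$ for $t\ge b_n$. So by (\ref{delta}) the integral of $1/|E_t|$ over $[b_n,a_n]$ is at least $(n+1)/C$.

One of the conditions in \cite{AR} is that $|f|\le1$ and $G=\log(1+\log(1/f))\in\Di$. In that case $\re G\ge\log\log(1/\ep)$ on $\Omega_\ep$. Integrating against a probability measure gives $\cp(\Omega_\ep)\le\|G\|^2(\log\log(1/\ep))^{-2}$. Thus Theorem \ref{sharp} contains this condition, with one power of $\log\log(1/\ep)$ to spare.

\section{Inequalities on trees and for positive kernels}

\subsection{A tree of arcs}\label{tree}

Write $|I|$ for the length of an arc $I\subset\T$ and $\zeta_I$ for its midpoint, and put $z_I=(1-|I|)\zeta_I$. The generation $\mathcal T_0$ consists of one closed arc of length $a_0=1/100$.

Suppose that $\mathcal T_n$ consists of $N_n$ disjoint closed arcs of length $a_n$, and put $\lambda_n=\log(1/a_n)$. Choose \emph{any} number $\delta_n$ with
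\begin{equation}
0<\delta_n\le\min\{a_n,\ e^{-(n+1)N_n}\},
\label{delta}
\end{equation}
and set
\[
b_n=\delta_na_n,\qquad \eta_n=\frac1{4(n+1)},\qquad
m_n=\left\lceil\exp\frac{(n+1)\lambda_n}{\delta_n}\right\rceil .
\]
For $I\in\mathcal T_n$ let $J(I)$ be the concentric arc of length $b_n$. Divide $J(I)$ into $m_n$ equal arcs, which we call \emph{cells}. The children of $I$ are the closed arcs concentric with these cells and of length
\[
a_{n+1}=\eta_nb_n/m_n .
\]
The children of all $I\in\mathcal T_n$ form $\mathcal T_{n+1}$. Let $K_n$ be the union of the arcs in $\mathcal T_n$, and let $E=\bigcap_nK_n$. Every arc of the tree meets $E$.

In the Bergman tree, the passage from $I$ to $J(I)$ is a long path without branching, and the passage from $J(I)$ to its cells is a full dyadic subtree.

\begin{lemma}\label{size}
We have
\begin{equation}
(n+1)\lambda_n\le\delta_n\lambda_{n+1}\le2(n+1)\lambda_n,\qquad
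\frac1{m_n}\le a_{n+1}\lambda_{n+1}^2 .
\label{param}
\end{equation}
Moreover $|E|=0$ and
\begin{equation}
\int_\T\log\frac4{\dist(\zeta,E)}\,|d\zeta|<\infty .
\label{entropy}
\end{equation}
\end{lemma}

\begin{proof}
Put $X=(n+1)\lambda_n/\delta_n$. Since $\lambda_n\ge4$ and $\delta_n\le a_n\le1/100$, we have $X\ge400$ and
\[
\frac1{\eta_nb_n}\le\frac{4(n+1)}{\delta_n^2}\le X^2 .
\]
Therefore $\lambda_{n+1}=\log m_n+\log(1/(\eta_nb_n))$ lies between $X$ and $X+1+2\log X\le2X$. Also $1/m_n=a_{n+1}/(\eta_nb_n)\le a_{n+1}X^2$. This proves (\ref{param}).

The lengths $L_n=|K_n|$ satisfy $L_{n+1}=\eta_n\delta_nL_n$. By (\ref{param}),
\[
L_{n+1}\lambda_{n+1}\le2(n+1)\eta_nL_n\lambda_n=\tfrac12L_n\lambda_n .
\]
Hence $L_n\lambda_n\le2^{-n}$, and $|E|=0$.

If the interior of an arc $B$ misses $E$, then the integral in (\ref{entropy}) over $B$ is at most $C|B|\log(10/|B|)$. The set $K_n\setminus K_{n+1}$ is made of two kinds of such arcs. Those in $I\setminus J(I)$ have length at least $a_n/4$ and total length at most $L_n$. Those inside cells have length at least $a_{n+1}$ and total length at most $L_{n+1}/\eta_n$. The integral over $K_0$ is thus at most
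\[
C\sum_n\left(L_n\lambda_n+\eta_n^{-1}L_{n+1}\lambda_{n+1}\right)\le C\sum_n(n+1)2^{-n}<\infty ,
\]
and the integral over the arc $\T\setminus K_0$ is finite too.
\end{proof}

\subsection{Propagation toward the root}

For $0<\gamma\le1$ and holomorphic $g$ put
\begin{equation}
\|g\|_{\Lambda_\gamma}=|g(0)|+\sup_{0<r<1}(1-r)^{1-\gamma}\int_\T|g'(r\zeta)|\,|d\zeta| .
\label{lip}
\end{equation}
Integral means increase with the radius, so the Cauchy-Schwarz inequality gives
\begin{equation}
\|g\|_{\Lambda_\gamma}\le C\|g\|_{B_2^\sigma},\qquad\gamma=\tfrac12-\sigma .
\label{embed}
\end{equation}

\begin{lemma}\label{step}
For each $\gamma\in(0,1]$ there is $n_0$ such that the following holds for $n\ge n_0$. If $\|g\|_{\Lambda_\gamma}\le1$, $I\in\mathcal T_n$, and
\[
|g(z_{I'})|\le a_{n+1}^{\gamma/2}\quad\text{for every child }I'\text{ of }I,
\]
then $|g(z_I)|\le a_n$.
\end{lemma}

\begin{proof}
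Write $J=J(I)$, $r=1-a_{n+1}$ and $g_r(\zeta)=g(r\zeta)$. Below, ``large $n$'' depends only on $\gamma$.

We first pass from the children to $J$. If $Q$ is the cell containing the child $I'$, then $z_{I'}\in rQ$. Hence
\[
|g_r(\zeta)|\le|g(z_{I'})|+\int_Q|g'(r\xi)|\,|d\xi|,\qquad\zeta\in Q .
\]
Average over the $m_n$ cells and use (\ref{param}). For large $n$ this gives
\begin{equation}
\frac1{|J|}\int_J|g_r|\le a_{n+1}^{\gamma/2}+\frac{a_{n+1}^{\gamma-1}}{m_n}
\le a_{n+1}^{\gamma/2}+a_{n+1}^{\gamma}\lambda_{n+1}^2\le a_{n+1}^{\gamma/3}.
\label{average}
\end{equation}

We now pass from $J$ to $I$. The point $z=z_I/r$ satisfies $a_n/2\le1-|z|\le a_n$, and $|\zeta-z|\le2a_n$ for $\zeta\in J$. So its Poisson kernel $P(\zeta)=(1-|z|^2)/(2\pi|\zeta-z|^2)$ satisfies
\[
P\le\frac1{a_n}\ \text{ on }\T,\qquad P\ge\frac1{16\pi a_n}\ \text{ on }J .
\]
By subharmonicity,
\[
\log|g(z_I)|\le\int_\T P\log^+|g_r|-\int_\T P\log^-|g_r| .
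\]
Integrating $g'$ along radii shows that $\int_\T|g_r|\le C_\gamma=2\pi+1/\gamma$. By Jensen's inequality the first term is at most $\log(1+C_\gamma/a_n)$, which is at most $2\lambda_n$ for large $n$. For the second term, Jensen's inequality, (\ref{average}) and (\ref{param}) give
\[
\int_\T P\log^-|g_r|\ge\frac{\delta_n}{16\pi}\,\frac1{|J|}\int_J\log\frac1{|g_r|}
\ge\frac{\gamma\,\delta_n\lambda_{n+1}}{48\pi}\ge\frac{\gamma(n+1)}{48\pi}\lambda_n .
\]
For large $n$ this is at least $3\lambda_n$. Hence $\log|g(z_I)|\le-\lambda_n$.
\end{proof}

The point of the next statement is that the constant $A$ does not appear in the conclusion.

\begin{proposition}\label{propagate}
Suppose that $\|g\|_{\Lambda_\gamma}<\infty$ and that $|g(z)|\le A\dist(z,E)^\gamma$ on $\D$ for some $A<\infty$. Then
\begin{equation}
|g(z_I)|\le a_n\|g\|_{\Lambda_\gamma},\qquad I\in\mathcal T_n,\quad n\ge n_0 .
\label{small}
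\end{equation}
\end{proposition}

\begin{proof}
We may assume $\|g\|_{\Lambda_\gamma}=1$. For $I\in\mathcal T_l$ we have $\dist(z_I,E)\le2a_l$. So for all sufficiently large $l$, depending on $A$, we have $|g(z_I)|\le a_l^{\gamma/2}$ for every $I\in\mathcal T_l$. Since $a_n\le a_n^{\gamma/2}$, Lemma \ref{step} can be applied successively with $n=l-1,l-2,\dots,n_0$.
\end{proof}

\subsection{Positive kernels}

A positive measure $\mu$ on $\D$ is a Carleson measure if $B_2^\sigma$ embeds boundedly in $L^2(\mu)$. By \cite[Lemma 24]{ARS}, this holds if and only if the integral operator with kernel $\re k$ is bounded on $L^2(\mu)$. If $\varphi$ is a multiplier of $B_2^\sigma$, then $\varphi$ is bounded, and the identity $\varphi'g=(\varphi g)'-\varphi g'$ shows that $|\varphi'|^2(1-|z|^2)^{2\sigma}dA$ is a Carleson measure. Positivity of $\re k$ lets us apply this fact to functions that are not holomorphic.

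\begin{lemma}\label{cauchy}
Let $\varphi$ be a multiplier of $B_2^\sigma$. For $h\in L^2_\sigma$ let
\[
Th(z)=\frac1\pi\int_\D\frac{h(\zeta)}{z-\zeta}\,dA(\zeta).
\]
Then $\overline\partial Th=h$ in $\D$, and
\[
\|Th\|_{L^2_\sigma}+\|\partial Th\|_{L^2_\sigma}+\|\varphi'\,Th\|_{L^2_\sigma}\le C_\varphi\|h\|_{L^2_\sigma}.
\]
\end{lemma}

\begin{proof}
Extend $h$ by zero. Since $2\sigma<1$, we have $h\in L^p(\mathbb C)$ for some $p>1$. So $\overline\partial Th=h$, and $\partial Th$ is the Beurling transform of $h$. The weight $\min\{1,|1-|z|^2|\}^{2\sigma}$ satisfies the $A_2$ condition in the plane. Hence the Beurling transform and the maximal operator $\mathcal M$ are bounded on the corresponding $L^2$ space \cite{CF}. As $|Th|\le C\mathcal Mh$ on $\D$, the first two terms are controlled.

For the third, note that $|1-z\overline\zeta|\le5|z-\zeta|$ when $|z-\zeta|\ge(1-|z|)/2$. Thus
\[
|Th(z)|\le C(1-|z|)\mathcal Mh(z)+CR|h|(z),\qquad Rh(z)=\int_\D\frac{h(\zeta)}{|1-z\overline\zeta|}\,dA(\zeta).
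\]
Since $(1-|z|)|\varphi'(z)|\le\|\varphi\|_\infty$, it remains to show that $R$ is bounded from $L^2_\sigma$ to $L^2(\mu)$, where $d\mu=|\varphi'|^2(1-|z|^2)^{2\sigma}dA$. The kernel of $RR^*$ is
\[
H(z,w)=\int_\D\frac{(1-|\zeta|^2)^{-2\sigma}}{|1-z\overline\zeta|\,|1-w\overline\zeta|}\,dA(\zeta).
\]
Put $\rho=|1-z\overline w|$. The larger of the two factors in the denominator is at least $\rho/4$. The set where a given factor is at most $s$ has $(1-|\zeta|^2)^{-2\sigma}dA$-measure at most $Cs^{2-2\sigma}$. Decomposing according to the size of the smaller factor, and using (\ref{pos}), we get
\[
H(z,w)\le C\sum_{s=2^{-j}\le2}\frac{s^{1-2\sigma}}{s+\rho}\le C\re k(z,w).
\]
As $\mu$ is a Carleson measure, the lemma of \cite{ARS} shows that $RR^*$ is bounded on $L^2(\mu)$.
\end{proof}

In the remaining three lemmas $\sigma=0$.

\begin{lemma}\label{cover}
If $S\subset\overline\D$ is covered by $N$ disks of radius $\rho<1/2$ centered on $\T$, then $\cp(S)\le N/\log(1/2\rho)$.
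\end{lemma}

\begin{proof}
Split the union of the disks into disjoint Borel sets $S_1,\dots,S_N$, each lying in one disk. For $z,w\in S_i\cap\overline\D$ we have $|1-z\overline w|\le2\rho$. Since $\re k>0$, a probability measure $\mu$ on $S$ satisfies
\[
\En(\mu)\ge\log\frac1{2\rho}\sum_i\mu(S_i)^2\ge\frac1N\log\frac1{2\rho}.
\]
\end{proof}

\begin{lemma}\label{equilibrium}
If $\Omega\subset\D$ is open and nonempty, there is a probability measure $\mu$ on $\overline\D$ with $\int\re k(z,w)\,d\mu(w)\ge1/\cp(\Omega)$ for all $z\in\Omega$.
\end{lemma}

\begin{proof}
On a compact $K\subset\Omega$ the kernel is continuous, so some probability measure $\mu_K$ minimizes the energy. Varying it toward the point mass at $z\in K$ gives $\int\re k(z,w)\,d\mu_K(w)\ge\En(\mu_K)\ge1/\cp(\Omega)$. Exhaust $\Omega$ by such sets and take a weak$^*$ limit. The inequality persists because $k(z,\cdot)$ is continuous on $\overline\D$ for each $z\in\D$.
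\end{proof}

Exponentials of holomorphic potentials were used in the study of cyclicity in \cite{BC} and \cite{EKR1}. We need a bound that depends only on the mass of the measure.

\begin{lemma}\label{double}
Let $\nu$ be a positive measure on $\overline\D$ of mass at most $1/2$, and let $\kappa>0$. Put
\[
V(z)=\int\log\frac1{1-z\overline w}\,d\nu(w),\qquad U=\re V,\qquad g=\exp(-\kappa e^V).
\]
Then $|g|\le\exp(-\kappa e^U/\sqrt2)$ and $\int_\D|g'|^2dA\le1$.
\end{lemma}

\begin{proof}
We have $|\operatorname{Im}V|\le\pi/4$, which gives the first bound. It follows that $|g'|^2\le\Phi'(U)|\nabla U|^2$, where
\[
\Phi(x)=\int_0^{\kappa e^x}ye^{-\sqrt2y}\,dy\in[0,\tfrac12].
\]
Since $U$ is harmonic, Green's formula gives
\[
\int_{|z|<r}\Phi'(U)|\nabla U|^2dA=\int_0^{2\pi}\Phi(U)\,r\,\partial_rU\,d\theta .
\]
The function $r\,\partial_rU=\int\re\frac{z\overline w}{1-z\overline w}\,d\nu(w)$ has mean zero on $|z|=r$ and is at least $-1/4$. Its positive part therefore has integral at most $\pi/2$, and the right side above is at most $\pi/4$.
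\end{proof}

\section{Cyclic vectors for the Besov-Sobolev spaces}

\subsection{The counterexample}

A gauge is an increasing continuous function $h$ on $[0,\infty)$ with $h(0)=0$.

\begin{theorem}\label{counter}
For every gauge $h$ there are a compact set $E\subset\T$ and an outer function $f$, infinitely differentiable on $\overline\D$, such that
\begin{enumerate}
\item the zero set of $f$ in $\overline\D$ is $E$;
\item $E$ has logarithmic capacity zero and $h$-Hausdorff measure zero;
\item $f$ is not cyclic in $B_2^\sigma$ for any $0\le\sigma<1/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Carry out the construction of Subsection \ref{tree}, choosing $\delta_n$ so small that, in addition to (\ref{delta}), $N_nh(b_n)\le1/(n+1)$. This is possible because $N_n$ is fixed before $\delta_n$ is chosen.

The set $E$ is covered by the $N_n$ arcs $J(I)$, $I\in\mathcal T_n$, each of length $b_n$. So its $h$-Hausdorff measure is zero. By Lemma \ref{cover} and (\ref{delta}), its logarithmic capacity is at most $N_n/\log(1/\delta_n)\le1/(n+1)$ for every $n$.

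By Lemma \ref{size} and Lemma \ref{outer} in the appendix, there is an outer function $f$, smooth on $\overline\D$, with zero set $E$ and with $|f(z)|\le C\dist(z,E)$. Fix $\sigma$, put $\gamma=1/2-\sigma$, and fix $I\in\mathcal T_{n_0}$. Proposition \ref{propagate} applies to $g=pf$ for every polynomial $p$, so
\[
|g(z_I)|\le a_{n_0}\|g\|_{\Lambda_\gamma}.
\]
By (\ref{embed}) both sides are continuous on $B_2^\sigma$. Hence the inequality holds for every $g\in[f]$. It fails for $g=1$, since $\|1\|_{\Lambda_\gamma}=1$ and $a_{n_0}<1$.
\end{proof}

\subsection{The case $0\le\sigma<1/2$: a criterion}

We collect some facts about multipliers. The Fej\'er means of a multiplier converge to it pointwise and have bounded multiplier norms. Since $[f]$ is weakly closed, it is invariant under all multipliers. It follows that the product of a cyclic multiplier and a cyclic function is cyclic.

The spaces $B_2^\sigma$, $0\le\sigma<1/2$, have equivalent norms with normalized complete Pick kernels \cite[Chapter 7]{AM}. Aleman, Hartz, M$^{\rm c}$Carthy and Richter \cite{AHMR} proved that every function in such a space is a quotient of two multipliers with cyclic denominator. Given a nonzero $f\in B_2^\sigma$, we may therefore fix multipliers $\varphi,\psi$ with
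\begin{equation}
\varphi=\psi f,\qquad\psi\text{ cyclic},\qquad|\varphi|\le1,\quad|\psi|\le1 .
\label{smirnov}
\end{equation}

The next proposition shows that smallness on one sublevel set at a time is enough to produce elements of $[f]$. The proof is a $\overline\partial$ correction of the kind used for corona problems \cite{Hor}.

\begin{proposition}\label{glue}
Let $\ep_j\to0$ and let $g_j\to g$ weakly in $B_2^\sigma$. If $|g_j|\le A\ep_j^2$ on $\Omega_{\ep_j}$, with $A$ independent of $j$, then $\psi^3g\in[f]$.
\end{proposition}

\begin{proof}
Fix a smooth $\chi_0:[0,\infty)\to[0,1]$ which is $0$ on $[0,1/4]$ and $1$ on $[1/2,\infty)$. Put
\[
\chi_j=\chi_0(|f|/\ep_j),\qquad G_j=\psi^2g_j,\qquad h_j=G_j\,\overline\partial\chi_j/f .
\]
We have $|f|\ge\ep_j/4$ on the support of $\chi_j$, and $|\nabla\chi_j|\le C\ep_j^{-1}|f'|\,1_{\Omega_{\ep_j}}$. Hence $|h_j|\le C|f'|\,1_{\Omega_{\ep_j}}$. As $\ep\to0$ the sets $\Omega_\ep$ decrease to the countable set of zeros of $f$ in $\D$. So $\|h_j\|_{L^2_\sigma}\to0$.

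The function $q_j=G_j\chi_j/f-Th_j$ is annihilated by $\overline\partial$, so it is holomorphic, and
\[
q_j'=\frac{G_j'\chi_j}f+\frac{G_j\,\partial\chi_j}f-\frac{\chi_jG_jf'}{f^2}-\partial Th_j .
\]
Each term lies in $L^2_\sigma$. For the third we use $G_jf'=g_j(\psi\varphi'-\varphi\psi')$, and for the fourth Lemma \ref{cauchy}. Thus $q_j\in B_2^\sigma$. Approximating $q_j$ by polynomials gives $\varphi q_j\in[\varphi]\subset[f]$.

Now consider the holomorphic function
\[
H_j=\psi^3g_j-\varphi q_j=\psi^3g_j(1-\chi_j)+\varphi\,Th_j .
\]
By Lemma \ref{cauchy}, $\|H_j\|_{L^2_\sigma}\le C\ep_j^2+C\|h_j\|_{L^2_\sigma}\to0$. By the same lemma,
\[
H_j'=(\psi^3g_j)'(1-\chi_j)-\psi^3g_j\,\partial\chi_j+\varphi'\,Th_j+\varphi\,\partial Th_j
\]
is bounded in $L^2_\sigma$. Therefore $H_j\to0$ weakly in $B_2^\sigma$, and $\psi^3g$ is the weak limit of $\varphi q_j\in[f]$.
\end{proof}

\begin{theorem}\label{criterion}
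Let $0\le\sigma<1/2$ and let $f\in B_2^\sigma$ be nonzero. The following conditions are equivalent:
\begin{enumerate}
\item $f$ is cyclic;
\item $\lim_{\ep\to0}\cp^{1/\ep^2}(\Omega_\ep)=0$;
\item $\liminf_{\ep\to0}\cp^{1/\ep^2}(\Omega_\ep)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $f$ is cyclic. Then so are $\varphi$ and $\varphi^3$. Given $\delta>0$, choose a polynomial $p$ with $\|1-p\varphi^3\|<\delta$. If $\nu$ is admissible for $\cp^{1/\ep^2}(\Omega_\ep)$, then $|\varphi|\le|f|<\ep$ on its support, so
\[
1=\int p\varphi^3\,d\nu+\int(1-p\varphi^3)\,d\nu\le\|p\|_\infty\,\ep+\delta\,\En(\nu)^{1/2}.
\]
Hence $\limsup_{\ep\to0}\cp^{1/\ep^2}(\Omega_\ep)\le\delta^2$, which proves condition 2. Clearly 2 implies 3.

For the last implication let $\mathcal K_\ep=\{g\in B_2^\sigma:|g|\le\ep^2\text{ on }\Omega_\ep\}$. We claim that
\begin{equation}
\dist(1,\mathcal K_\ep)^2\le\cp^{1/\ep^2}(\Omega_\ep).
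\label{dual}
\end{equation}
Suppose $\dist(1,\mathcal K_\ep)>\delta>0$. The set $\mathcal K_\ep$ is closed, convex and balanced. So there are a functional $\ell$ of norm one and a number $s$ with
\[
\sup_{\mathcal K_\ep}|\ell|<s<|\ell(1)|-\delta .
\]
By the bipolar theorem, $\ell/s$ lies in the norm closed absolutely convex hull of the functionals $g\mapsto\ep^{-2}g(z)$, $z\in\Omega_\ep$. Thus $\ell$ is a norm limit of finitely supported measures $\nu_i$ on $\Omega_\ep$ of variation at most $s\ep^{-2}$. For large $i$ we have $|\nu_i(\Omega_\ep)|>s$, so $\nu_i/\nu_i(\Omega_\ep)$ is admissible. Its energy tends to $|\ell(1)|^{-2}<\delta^{-2}$. This proves (\ref{dual}).

If condition 3 holds, (\ref{dual}) provides $\ep_j\to0$ and $g_j\in\mathcal K_{\ep_j}$ with $g_j\to1$. By Proposition \ref{glue}, $[f]$ contains the cyclic function $\psi^3$.
\end{proof}

\subsection{The case $\sigma=0$: the sharp rate in the Dirichlet space}

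We need a localization lemma due in substance to Korenblum \cite{Kor}; see also \cite{EKR2}. Let $\varphi\in\Di$ be outer with $|\varphi|\le1$, and put $u=-\log|\varphi|$ on $\T$. Let $\Gamma\subset\T$ be a finite union of arcs, with set of endpoints $S$, and define
\[
F_\Gamma(z)=\frac1{2\pi}\int_\Gamma\frac{\zeta+z}{\zeta-z}\,u(\zeta)\,|d\zeta|,\qquad
\varphi_\Gamma=e^{-F_\Gamma},\qquad p_\Gamma(z)=\prod_{a\in S}(z-a)^2 .
\]
Then $|\varphi_\Gamma|\le1$, and $\varphi_\Gamma$ is a unimodular constant times $\varphi\exp F_{\T\setminus\Gamma}$.

\begin{lemma}\label{local}
The norm of $p_\Gamma\varphi_\Gamma^2$ in $\Di$ is bounded by a constant depending only on $\varphi$ and the number of points in $S$.
\end{lemma}

\begin{proof}
Put $\rho=\dist(z,S)$. Since $|p_\Gamma(z)|\le C\rho^2$, it suffices to show that
\[
|\varphi_\Gamma'(z)|\le C(|\varphi'(z)|+\rho^{-2}).
\]
If $z/|z|\notin\Gamma$, then $\dist(z,\Gamma)\ge\rho$ and $|\varphi_\Gamma'(z)|\le|F_\Gamma'(z)|\le C\rho^{-2}$. If $1-|z|\ge\rho^2$, then $|\varphi_\Gamma'(z)|\le(1-|z|)^{-1}\le\rho^{-2}$. In the remaining case $\dist(z,\T\setminus\Gamma)\ge\rho$ and $1-|z|<\rho^2$. Then $\re F_{\T\setminus\Gamma}(z)\le C$ and $|F_{\T\setminus\Gamma}'(z)|\le C\rho^{-2}$, and we differentiate $\varphi\exp F_{\T\setminus\Gamma}$.
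\end{proof}

\begin{theorem}\label{sharp}
Let $\sigma=0$.
\begin{enumerate}
\item Every outer $f\in\Di$ that satisfies (\ref{loglog}) is cyclic.
\item Let $\omega$ be any positive increasing function with $\omega(t)\to\infty$ as $t\to\infty$. The noncyclic outer function in Theorem \ref{counter} can be chosen so that
\[
\liminf_{\ep\to0}\ \frac{\cp(\Omega_\ep)\,\log\log(1/\ep)}{\omega(\log(1/\ep))}=0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with the first statement. Take $\varphi,\psi$ as in (\ref{smirnov}). The function $\psi$ is cyclic and hence outer, so $\varphi$ is outer. Choose $0<L<\infty$ and $\ep_j=e^{-t_j}\to0$ with $\cp(\Omega_{\ep_j})\le L/\log t_j$. If some $\Omega_\ep$ is empty, Proposition \ref{glue} applies with $g_j=1$ and we are done. Otherwise Lemma \ref{equilibrium} gives probability measures $\mu_j$ on $\overline\D$ with
\begin{equation}
\int\log\frac1{|1-z\overline w|}\,d\mu_j(w)\ge\frac{\log t_j}L-1,\qquad z\in\Omega_{\ep_j}.
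\label{big}
\end{equation}
Passing to a subsequence, we may assume that $\mu_j\to\mu$ weak$^*$. Let $Z$ be the finite set of $a\in\T$ with $\mu(\{a\})\ge1/(4L)$.

Let $\Gamma$ be a union of small disjoint open arcs centered at the points of $Z$. (If $Z$ is empty, then $\Gamma$ is empty and $p_\Gamma=\varphi_\Gamma=1$.) Let $\Delta$ be a union of open disks centered at the points of $Z$, so small that $\Delta$ has positive distance from $\T\setminus\Gamma$. Then $F_{\T\setminus\Gamma}$ is bounded on $\Delta\cap\D$, so
\begin{equation}
|\varphi_\Gamma|\le C_\Gamma|\varphi|\le C_\Gamma\ep_j\quad\text{on }\Delta\cap\Omega_{\ep_j}.
\label{atoms}
\end{equation}
Cover the compact set $\T\setminus\Delta$ by finitely many open disks $D_i$, of radii $r_i\le1$, whose closed doubles have $\mu$-measure less than $1/(4L)$. Since $f$ has no zeros in $\D$, for large $j$ we have
\[
\Omega_{\ep_j}\subset\Delta\cup\bigcup_iD_i,\qquad\mu_j(2D_i)\le\frac1{4L}\ \text{ for all }i.
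\]

Apply Lemma \ref{double} with $\kappa=t_j^{-1/2}$ and with $\nu$ equal to $2L\mu_j$ restricted to $2D_i$. Call the resulting functions $U_{ij}$ and $g_{ij}$. If $z\in D_i$ and $w\notin2D_i$, then $|1-z\overline w|\ge|z-w|\ge r_i$. So (\ref{big}) gives
\[
U_{ij}\ge2\log t_j-2L\left(1+\log\frac1{r_i}\right)\quad\text{on }D_i\cap\Omega_{\ep_j}.
\]
Consequently, for large $j$,
\begin{equation}
|g_{ij}|\le\exp(-c_it_j^{3/2})\le\ep_j^2\quad\text{on }D_i\cap\Omega_{\ep_j},
\label{away}
\end{equation}
where $c_i>0$. Moreover $|g_{ij}|\le1$, and the $g_{ij}$ are bounded in $\Di$. Since $\kappa\to0$ and the potentials are bounded at each point of $\D$, we have $g_{ij}\to1$ pointwise as $j\to\infty$.

It follows that the functions
\[
g_j=p_\Gamma\varphi_\Gamma^2\prod_ig_{ij}
\]
are bounded in $\Di$ and converge weakly to $p_\Gamma\varphi_\Gamma^2$. By (\ref{atoms}) and (\ref{away}), $|g_j|\le C\ep_j^2$ on $\Omega_{\ep_j}$, with $C$ independent of $j$. Proposition \ref{glue} now gives $\psi^3p_\Gamma\varphi_\Gamma^2\in[f]$.

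Let the arcs of $\Gamma$ shrink to their centers. Then $\varphi_\Gamma\to1$ pointwise, and Lemma \ref{local} shows that $p_\Gamma\varphi_\Gamma^2\to\prod_{a\in Z}(z-a)^4$ weakly. Hence
\[
\psi^3\prod_{a\in Z}(z-a)^4\in[f].
\]
Each factor $z-a$ is cyclic. Indeed, a functional $\ell$ annihilating $[z-a]$ has $|\ell(z^m)|=|\ell(1)|$ for all $m$, while $\sum_m|\ell(z^m)|^2/(m+1)<\infty$, so $\ell=0$. Thus $[f]$ contains a product of cyclic multipliers, and $f$ is cyclic.

For the second statement, choose $\delta_n$ in the proof of Theorem \ref{counter} so small that also $\omega(1/b_n)\ge(n+1)N_n$. By Lemma \ref{outer} there is $C_0\ge1$ with $|f(z)|\ge\exp(-C_0/\dist(z,E))$. Put $t_n=C_0/b_n$ and $\ep_n=e^{-t_n}$. Every point of $\Omega_{\ep_n}$ is within $b_n$ of $E$, so $\Omega_{\ep_n}$ is covered by the $N_n$ disks of radius $2b_n$ centered at the points $\zeta_I$, $I\in\mathcal T_n$. By Lemma \ref{cover}, for large $n$,
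\[
\cp(\Omega_{\ep_n})\log t_n\le\frac{N_n\log(C_0/b_n)}{\log(1/4b_n)}\le2N_n\le\frac{2\,\omega(t_n)}{n+1}.
\]
This completes the proof.
\end{proof}

\section{Appendix: Outer functions with prescribed zeros}

The existence of smooth outer functions vanishing on a set that satisfies (\ref{entropy}) goes back to Carleson \cite{Car}, and in the infinitely differentiable case to Taylor and Williams \cite{TW} among others. We include a proof because Theorem \ref{sharp} also uses a lower bound.

\begin{lemma}\label{outer}
Let $E\subset\T$ be a nonempty compact set of measure zero satisfying (\ref{entropy}), and put $\rho(z)=\dist(z,E)$. There is an outer function $f$, infinitely differentiable on $\overline\D$, such that for every $M>0$,
\[
\exp(-C_0/\rho(z))\le|f(z)|\le C_M\,\rho(z)^M,\qquad z\in\overline\D\setminus E .
\]
\end{lemma}

\begin{proof}
By (\ref{entropy}) there is a positive decreasing function $v$ on $(0,3]$ such that $v(s)/\log(1/s)\to\infty$ as $s\to0$ and $v\circ\rho$ is integrable on $\T$. Put
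\[
F(z)=\int_\T\frac{v(\rho(\zeta))}{1+\rho(\zeta)-z\overline\zeta}\,|d\zeta|,\qquad f=e^{-F}.
\]
For $z\in\overline\D$ the denominator has real part at least $\rho(\zeta)$. Its modulus is at least $\max\{\rho(\zeta),|z-\zeta|\}\ge\rho(z)/2$. Hence
\begin{equation}
|F^{(m)}(z)|\le C_m'\,\rho(z)^{-m-1},\qquad m\ge0,
\label{deriv}
\end{equation}
and the case $m=0$ is the lower bound for $|f|$.

For $\zeta\notin E$ the real part of the integrand is positive and harmonic in a neighborhood of $\overline\D$. By Tonelli's theorem $\re F$ is the Poisson integral of its boundary values. So $f$ is outer.

Let $z\in\T\setminus E$. On the arc $|\zeta-z|\le\rho(z)/2$ we have $\rho(z)/2\le\rho(\zeta)\le3\rho(z)/2$, and the real part of the reciprocal of the denominator is at least $1/(8\rho(z))$. The arc has length at least $\rho(z)$, so $\re F(z)\ge v(3\rho(z)/2)/8$. Thus for each $M$ there is $C$ such that
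\[
\re F(z)\ge M\log\frac1{|z-\xi|}-C,\qquad z\in\T\setminus E,\quad\xi\in E .
\]
Taking Poisson integrals extends this inequality to $z\in\D$, and choosing $\xi$ nearest to $z$ gives the upper bound for $|f|$. Finally, (\ref{deriv}) gives $|f^{(m)}|\le C|f|\rho^{-2m}$, so every derivative of $f$ is bounded in $\D$.
\end{proof}

\end{document}
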